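\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[left=3.4cm,right=3.4cm,top=3.5cm,bottom=3.3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setenumerate{label={\rm(\alph*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\mA}{\mathscr{A}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mQ}{\mathscr{Q}}
\newcommand{\Leb}{\mathscr{L}^{n}}
\newcommand{\test}{\mathcal{T}}
\newcommand{\rsym}{\R^{n\times n}_{\mathrm{sym}}}
\newcommand{\lebe}{\mathrm{L}}
\newcommand{\hold}{\mathrm{C}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\di}{div}
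\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Heat flow truncations and divsym-quasiconvex hulls]
{On heat flow truncations and\\ symmetric div-quasiconvex hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of \textsc{Behn, Gmeineder \& Schiffer}
that all $p$-symmetric div-quasiconvex hulls of a compact set agree,
$1\leq p\leq\infty$, and of the $\lebe^{\infty}$-truncation theorem behind it.
The truncation is obtained by stopping the heat flow at a time that depends on
the distance to the good set. The argument works in every dimension and extends
to all operators of constant rank, which confirms a conjecture of the same
authors.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Aim and scope}
In the limit analysis of a perfectly plastic body, an admissible stress is a
divergence-free field of symmetric matrices with values in a compact set $K$,
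the elastic domain. For some materials, such as silica glass, $K$ is not convex.
Finely oscillating admissible stresses can then have averages outside $K$, and
the static problem has to be relaxed. \textsc{Conti, M\"uller \& Ortiz}
\cite{CMO} introduced a scale of hulls $K^{(p)}$, $1\leq p\leq\infty$, for this
purpose. They showed that the hulls agree for $1<p<\infty$ and asked about the
endpoints in dimensions $n\geq3$ \cite[Thm.~3.6, Rem.~3.9]{CMO}.

For $n=3$ the question was answered by \textsc{Behn, Gmeineder \& Schiffer}
\cite{BGS} by means of an intricate truncation of symmetric solenoidal fields.
The aim of this paper is to obtain their results from a single formula, for
which the differential constraint holds by inspection.

\subsection{Divsym-quasiconvexity and the main result}
Let $n\geq2$, let $\T_n=\R^n/\mathbb{Z}^n$, and let $\test$ be the space of all
$\varphi\in\hold^{\infty}(\T_n;\rsym)$ with mean zero and $\di\varphi=0$, where
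the divergence is taken row by row. For continuous $f\colon\rsym\to[0,\infty)$
put
\begin{equation*}
\mQ f(\xi):=\inf_{\varphi\in\test}\int_{\T_n}f(\xi+\varphi(x))\dif x .
\end{equation*}
We call $f$ \emph{symmetric div-quasiconvex} if $\mQ f=f$. Given a non-empty
compact set $K\subset\rsym$ and $1\leq p<\infty$, write
$f_p:=\dist^p(\cdot,K)$. The hulls in question are
\begin{align*}
K^{(p)}&:=\{\xi\colon\mQ f_p(\xi)=0\},\\
K^{(\infty)}&:=\{\xi\colon g(\xi)\leq\max\nolimits_K g
\text{ for all symmetric div-quasiconvex }g\in\hold(\rsym;[0,\infty))\}.
\end{align*}

\begin{theorem}[Main result]\label{thm:hulls}
Let $n\geq 2$ and let $K\subset\rsym$ be non-empty and compact. Then
$K^{(1)}=K^{(p)}=K^{(\infty)}$ for all $1\leq p\leq\infty$.
\end{theorem}

The case $n=3$ is \cite[Thm.~1.1]{BGS}. The substantial inclusion is
$K^{(1)}\subset K^{(\infty)}$. To prove it, one has to replace test fields that
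approach $K$ in $\lebe^1$ by uniformly bounded ones.

\subsection{A truncation theorem and its context}
This replacement is provided by the next theorem, which for $n=3$ is
\cite[Thm.~1.2]{BGS}.

\begin{theorem}[Truncation]\label{thm:trunc}
Let $\Omega$ be $\R^n$ or $\T_n$. There is $C=C(n)>0$ such that for every
$u\in\lebe^1(\Omega;\rsym)$ with $\di u=0$ and every $\lambda>0$ there exists
$u_\lambda\in\lebe^1(\Omega;\rsym)$ with
\begin{enumerate}
\item\label{it:bound} $\|u_\lambda\|_{\lebe^\infty(\Omega)}\leq C\lambda$,
\item\label{it:stab} $\|u-u_\lambda\|_{\lebe^1(\Omega)}
\leq C\int_{\{|u|>\lambda\}}|u|\dif x$,
\item\label{it:small} $\Leb(\{u\neq u_\lambda\})
\leq C\lambda^{-1}\int_{\{|u|>\lambda\}}|u|\dif x$,
\item\label{it:div} $\di u_\lambda=0$ in the sense of distributions.
\end{enumerate}
\end{theorem}

For gradients, truncations of this kind are due to \textsc{Zhang} \cite{Zhang},
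and for closed differential forms to \textsc{Schiffer} \cite{Schiffer}. The
approach of \cite{CMO} is to truncate a potential of $u$. It relies on singular
integrals and is therefore confined to $1<p<\infty$. The construction in
\cite{BGS}, the only previous proof of Theorem~\ref{thm:trunc} known to us,
takes a Whitney cover of the bad set and forms triple sums of fluxes and moments
of $u$ over triangles spanned by the cubes. Most of the work there goes into
checking that the result is solenoidal, first inside the bad set and then across
its boundary. The proof below needs no Whitney cover, no surface integrals and
no singular integrals. It yields the truncation as a bounded pointwise limit of
smooth solenoidal fields, so no separate argument is needed at the boundary of
the bad set.

Several of our ingredients have a history. Splitting a function by cutting a
reproducing formula along a region of the upper half-space goes back to
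\textsc{Calder\'on} \cite{Calderon} and \textsc{Chang \& Fefferman} \cite{CF}.
It was used for exact forms by \textsc{Lou \& McIntosh} \cite{LM}, in the
setting of Hardy spaces. \textsc{Gallenm\"uller} \cite{Gallenmueller} truncates
potentials of order one or two by mollifying with a variable radius, assuming a
uniform bound on their highest derivatives. The choice of the bad set and the
passage from Theorem~\ref{thm:trunc} to Theorem~\ref{thm:hulls} are standard,
and we follow \cite{Zhang,BGS}. Our contribution is the formula \eqref{eq:def}
and its pointwise estimate.

\subsection{Organisation of the paper}
Section~\ref{sec:prelim} recalls three standard facts, and
Section~\ref{sec:idea} introduces the operator on which the construction rests.
Theorems~\ref{thm:trunc} and~\ref{thm:hulls} are proved in
Sections~\ref{sec:trunc} and~\ref{sec:hulls}. Section~\ref{sec:general} extends
both to operators of constant rank, and the Appendix supplies a routine lemma in
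the generality required there.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $\Omega$ is $\R^n$ or $\T_n$. We regard maps on $\T_n$ as periodic
maps on $\R^n$. Convolutions, distances and maximal functions are always formed
on $\R^n$, whereas norms and measures on $\T_n$ refer to one period cell. For a
Schwartz function $\phi$ and $r>0$ we write $\phi_{(r)}:=r^{-n}\phi(\cdot/r)$.
The value of $C$ may change from line to line.

\subsection{Maximal operator and bad sets}
The centred maximal function
\begin{equation*}
\mM u(x):=\sup_{r>0}\frac{1}{\Leb(B_r(x))}\int_{B_r(x)}|u|\dif y
\end{equation*}
is lower semicontinuous and satisfies
$\Leb(\{\mM u>\lambda\})\leq C(n)\lambda^{-1}\|u\|_{\lebe^1(\Omega)}$; see
\cite[Ch.~I, \S1]{Stein}. The periodic case of this inequality follows from the
Euclidean one. Indeed, balls of radius at most $1$ centred in a given cell meet
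at most $3^n$ cells. Averages over larger balls are at most
$C\|u\|_{\lebe^1(\T_n)}$, and if this number exceeds $\lambda$, the inequality
is trivial.

\begin{lemma}\label{lem:bad}
For $u\in\lebe^1(\Omega)$ and $\lambda>0$, the open set
$\mO_\lambda:=\{\mM u>2\lambda\}$ satisfies
\begin{equation*}
\Leb(\mO_\lambda)\leq\frac{C(n)}{\lambda}\int_{\{|u|>\lambda\}}|u|\dif x .
\end{equation*}
\end{lemma}
\begin{proof}
With $h:=|u|\one_{\{|u|>\lambda\}}$ we have $|u|\leq\lambda+h$, and so
$\mO_\lambda\subset\{\mM h>\lambda\}$.
\end{proof}

\begin{lemma}\label{lem:max}
Let $\phi$ be a Schwartz function, $j\in\N_0$ and $u\in\lebe^1(\Omega)$. Then
\begin{equation*}
|\nabla^j(\phi_{(r)}*u)(x)|\leq C(n,j,\phi)\,r^{-j}\,\mM u(z)
\qquad\text{whenever }|x-z|\leq3r .
\end{equation*}
\end{lemma}
\begin{proof}
Since $1+|y-z|/r\leq4(1+|y-x|/r)$, the decay of $\nabla^j\phi$ gives
\begin{equation*}
|\nabla^j\phi_{(r)}(x-y)|\leq\frac{Cr^{-n-j}}{(1+|y-z|/r)^{n+1}}
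\leq Cr^{-j}\sum_{i=0}^{\infty}2^{-i}\,
\frac{\one_{B_{2^ir}(z)}(y)}{(2^ir)^n}.
\end{equation*}
Multiply by $|u(y)|$ and integrate in $y$.
\end{proof}

\subsection{Envelopes}
The following fact is due to \textsc{Fonseca \& M\"uller}
\cite[Prop.~3.4]{FM}; see \cite[Lem.~2.4, 2.6]{CMO} for the present setting. It
is only needed for the easy inclusion $K^{(\infty)}\subset K^{(p)}$, and a proof
is recalled in the Appendix.

\begin{lemma}\label{lem:env}
For $1\leq p<\infty$, the function $\mQ f_p$ is continuous and symmetric
div-quasiconvex.
\end{lemma}

\section{On the construction of the truncation}\label{sec:idea}
For $w\in\hold^\infty(\R^n;\rsym)$ define
\begin{equation}\label{eq:B}
\B w:=\Delta w-\nabla\di w-(\nabla\di w)^{\top}+(\di\di w)\,I .
\end{equation}
Up to a constant factor, this is the Euclidean version of the linearised
Einstein operator in trace-reversed variables; cf.\ \cite[\S18.1]{MTW}. The
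field $\B w$ is symmetric, and
\begin{equation}\label{eq:Bprop}
\di\B w=0\quad\text{for every }w,
\qquad\qquad
\B w=\Delta w\quad\text{if }\di w=0 .
\end{equation}
The second property is evident. For the first, put $a:=\di w$ and compute
\begin{equation*}
\sum_j\partial_j(\B w)_{ij}
=\Delta a_i-\Delta a_i-\partial_i\di a+\partial_i\di a=0 .
\end{equation*}

By \eqref{eq:Bprop}, the heat flow of a solenoidal field $u$ can be written as
\begin{equation*}
e^{\tau\Delta}u=u+\B\int_0^{\tau}e^{t\Delta}u\dif t .
\end{equation*}
The right-hand side remains symmetric and solenoidal when $\tau$ is allowed to
depend on $x$. We would like to take $\tau(x)=\dist^2(x,F)$, where $F$ is the
good set $\{\mM u\leq2\lambda\}$. Then nothing changes on $F$. Off $F$, the flow
has run long enough for Lemma~\ref{lem:max} to control it by $\lambda$, and the
terms created by differentiating $\tau$ are of the same size. As the distance is
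not smooth, we shall stop the flow with a smooth cut-off. We also start it at a
small positive time, so that all fields are smooth, and we use $r=\sqrt t$ as
the variable.

\section{Construction of the truncation and the proof of
Theorem~\ref{thm:trunc}}\label{sec:trunc}

\begin{proposition}\label{prop:main}
Let $u\in\lebe^1(\Omega;\rsym)$ satisfy $\di u=0$. Let $F\subset\Omega$ be
closed and non-empty, and suppose that $\mM u\leq\lambda$ on $F$. Then there is
$v\in\lebe^\infty(\Omega;\rsym)$ with
\begin{equation*}
\di v=0,\qquad v=u\ \text{ a.e.\ on }F,\qquad
\|v\|_{\lebe^\infty(\Omega)}\leq C(n)\lambda .
\end{equation*}
\end{proposition}

\begin{proof}
\emph{Step 1: Definition.} Let $G(x):=(4\pi)^{-n/2}e^{-|x|^2/4}$ and
$U_r:=G_{(r)}*u=e^{r^2\Delta}u$. The fields $U_r$ are smooth and solenoidal, so
the heat equation and \eqref{eq:Bprop} give
\begin{equation}\label{eq:heat}
\partial_rU_r=2r\,\B U_r .
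\end{equation}
Put $d:=\dist(\cdot,F)$, fix $\rho\in\hold_c^\infty(B_1(0))$ with $\int\rho=1$,
and let $\chi_r:=\rho_{(r)}*\one_{\{d>2r\}}$. As $d$ is $1$-Lipschitz,
\begin{equation}\label{eq:cut}
\chi_r=0\ \text{ on }\{d<r\},\qquad
\chi_r=1\ \text{ on }\{d>3r\},\qquad
|\nabla^j\chi_r|\leq C(n,j)\,r^{-j}.
\end{equation}
For $\eps>0$ we define
\begin{equation}\label{eq:def}
v_\eps:=U_\eps+\B\int_\eps^\infty\chi_rU_r\,2r\dif r .
\end{equation}
On any bounded subset of $\R^n$, the integrand vanishes for large $r$ by
\eqref{eq:cut}, and each of its spatial derivatives is bounded uniformly in
$r\geq\eps$. Hence $v_\eps$ is smooth and $\B$ may be taken under the integral.
Moreover, $v_\eps$ is symmetric, it is periodic if $\Omega=\T_n$, and
$\di v_\eps=0$ by \eqref{eq:Bprop}.

\emph{Step 2: The $\lebe^\infty$-bound.} Fix $x$ and put
$s:=\max\{\eps,d(x)/3\}$. If $\eps<r<s$, then $d(x)>3r$. Thus $\chi_r=1$ near
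$x$, and $2r\,\B(\chi_rU_r)(x)=\partial_rU_r(x)$ by \eqref{eq:heat}. If $r>3s$,
then $d(x)<r$, and $\chi_r=0$ near $x$. Therefore
\begin{equation}\label{eq:point}
v_\eps(x)=U_s(x)+\int_s^{3s}\B(\chi_rU_r)(x)\,2r\dif r .
\end{equation}
Choose $z\in F$ with $|x-z|=d(x)\leq3s$. For $r\geq s$, Lemma~\ref{lem:max}
yields $|\nabla^jU_r(x)|\leq C\lambda r^{-j}$ for $j=0,1,2$. By \eqref{eq:cut}
and the product rule, $|\B(\chi_rU_r)(x)|\leq C\lambda r^{-2}$. We conclude that
\begin{equation}\label{eq:bound}
|v_\eps(x)|\leq C\lambda+C\lambda\int_s^{3s}\frac{\mathrm{d}r}{r}
=C(1+\log3)\,\lambda .
\end{equation}

\emph{Step 3: The limit $\eps\to0$.} If $x\in F$, then every $\chi_r$ vanishes
near $x$, so $v_\eps(x)=U_\eps(x)$. Also, $U_\eps\to u$ in $\lebe^1(\Omega)$,
and hence a.e.\ along some sequence $\eps\to0$. If $x\notin F$, then
\eqref{eq:point} does not depend on $\eps$ once $\eps\leq d(x)/3$. Along this
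sequence, $v_\eps$ therefore converges a.e.\ to a symmetric field $v$ which
equals $u$ a.e.\ on $F$. By \eqref{eq:bound}, $|v|\leq C\lambda$ and the
convergence also holds in the sense of distributions. Hence $\di v=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trunc}]
Let $F:=\Omega\setminus\mO_\lambda=\{\mM u\leq2\lambda\}$. If $F$ is empty, put
$u_\lambda:=0$. Otherwise, let $u_\lambda$ be the field given by
Proposition~\ref{prop:main}, with $2\lambda$ in place of $\lambda$. In both
cases \ref{it:bound} and \ref{it:div} hold, and $u_\lambda=u$ a.e.\ outside
$\mO_\lambda$. Thus \ref{it:small} follows from Lemma~\ref{lem:bad}. The same
lemma gives
\begin{equation*}
\|u-u_\lambda\|_{\lebe^1(\Omega)}
\leq\int_{\mO_\lambda}(|u|+C\lambda)\dif x
\leq\int_{\{|u|>\lambda\}}|u|\dif x+(C+1)\lambda\Leb(\mO_\lambda)
\leq C\int_{\{|u|>\lambda\}}|u|\dif x .
\end{equation*}
This is \ref{it:stab}, and it also shows that $u_\lambda\in\lebe^1$.
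\end{proof}

\section{Proof of Theorem~\ref{thm:hulls}}\label{sec:hulls}
Let $1\leq p<\infty$. By Lemma~\ref{lem:env}, the function $\mQ f_p$ is
admissible in the definition of $K^{(\infty)}$, and it vanishes on $K$. By
H\"older's inequality, $(\mQ f_1)^p\leq\mQ f_p$. Hence
$K^{(\infty)}\subset K^{(p)}\subset K^{(1)}$.

Conversely, let $\xi\in K^{(1)}$ and choose $u_j\in\xi+\test$ with
$\int_{\T_n}f_1(u_j)\dif x\to0$. Fix $\lambda>0$ such that
$|\eta|\leq\lambda/2$ for all $\eta\in K$. Then $|\eta|\leq2f_1(\eta)$ whenever
$|\eta|>\lambda$, so $\int_{\{|u_j|>\lambda\}}|u_j|\dif x\to0$. Applying
Theorem~\ref{thm:trunc} and mollifying, we obtain solenoidal fields
$w_j\in\hold^\infty(\T_n;\rsym)$ with
\begin{equation*}
|w_j|\leq C\lambda,\qquad\|w_j-u_j\|_{\lebe^1(\T_n)}\to0 .
\end{equation*}
In particular, $\int_{\T_n}f_1(w_j)\dif x\to0$, and the means $\xi_j$ of $w_j$
converge to $\xi$.

Now let $g\in\hold(\rsym;[0,\infty))$ be symmetric div-quasiconvex and let
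$\delta>0$. By continuity and compactness, there is $C_\delta$ such that
$g\leq\max_Kg+\delta+C_\delta f_1$ on the ball $\{|\eta|\leq C\lambda\}$. Since
$w_j-\xi_j\in\test$,
\begin{equation*}
g(\xi_j)\leq\int_{\T_n}g(w_j)\dif x
\leq\max_Kg+\delta+C_\delta\int_{\T_n}f_1(w_j)\dif x .
\end{equation*}
Letting $j\to\infty$ and then $\delta\to0$ gives $g(\xi)\leq\max_Kg$. Thus
$\xi\in K^{(\infty)}$, and the proof is complete.\qed

\section{Truncations for operators of constant rank}\label{sec:general}
The preceding proofs do not depend on this section. Let $V,W$ be Euclidean
spaces, and let $\mA=\sum_{|\alpha|=k}\mA_\alpha\partial^\alpha$, with $k\geq1$
and linear maps $\mA_\alpha\colon V\to W$, be a non-zero operator of
\emph{constant rank}. This means that
$\mA[\zeta]:=\sum_{|\alpha|=k}\mA_\alpha\zeta^\alpha$ has the same rank
$\nu\geq1$ for all $\zeta\in\R^n\setminus\{0\}$. We define $\test$, $\mQ$ and
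the hulls of $K\subset V$ as before, with $V$ and $\mA$ in place of $\rsym$ and
$\di$.

\begin{theorem}\label{thm:general}
Theorems~\ref{thm:hulls} and~\ref{thm:trunc} hold with $V$ and $\mA$ in place of
$\rsym$ and $\di$, the constant $C$ now depending on $\mA$.
\end{theorem}

The truncation statement was conjectured at the end of \cite[Sec.~6]{BGS} for
operators in exact sequences of constant rank over $\mathbb{C}$. Such operators
have constant rank over $\R$, so Theorem~\ref{thm:general} contains that
conjecture. All we need is a substitute for \eqref{eq:Bprop}, and this is
furnished by the potential operator of \textsc{Rai\c{t}\u{a}} \cite{Raita},
whose construction we recall.

\begin{lemma}\label{lem:pot}
Let $m:=2k\nu$. There are a real homogeneous polynomial $q$ of degree $m$,
positive on $\R^n\setminus\{0\}$, and a homogeneous operator $\B$ of order $m$
from $V$ to $V$ with constant real coefficients, such that for
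$L:=-q(-\mathrm{i}\nabla)$ and smooth $w$,
\begin{equation*}
\mA\B w=0\quad\text{for every }w,
\qquad\qquad
\B w=Lw\quad\text{if }\mA w=0 .
\end{equation*}
\end{lemma}
\begin{proof}
Put $S(\zeta):=\mA[\zeta]^\top\mA[\zeta]$, and let $\sigma_j(\zeta)$ be the
$j$-th elementary symmetric function of its eigenvalues, with $\sigma_0=1$. Up
to sign, $\sigma_j$ is a coefficient of the characteristic polynomial of $S$,
so it is a homogeneous polynomial of degree $2kj$ in $\zeta$. Define
\begin{equation*}
q:=\sigma_\nu,\qquad P:=\sum_{j=0}^{\nu}\sigma_{\nu-j}(-S)^j .
\end{equation*}
For $\zeta\neq0$, the symmetric map $S(\zeta)$ has exactly $\nu$ non-zero
eigenvalues $\mu_1,\dots,\mu_\nu$, and they are positive. Hence
$q=\prod_i\mu_i>0$ and $P=\prod_i(\mu_iI-S)$. By the spectral theorem,
$P(\zeta)$ maps into $\ker S(\zeta)=\ker\mA[\zeta]$, so
$\mA[\zeta]P(\zeta)=0$. The definition of $P$ also shows that
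$P(\zeta)-q(\zeta)I=R(\zeta)\mA[\zeta]$ for a matrix-valued polynomial $R$. Thus
$\B:=-P(-\mathrm{i}\nabla)$ has both properties. Its coefficients are real
because $m$ is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
In the proof of Proposition~\ref{prop:main}, take $\B$ from Lemma~\ref{lem:pot}
and replace the Gaussian by
\begin{equation*}
G(x):=(2\pi)^{-n}\int_{\R^n}e^{\mathrm{i}x\cdot\zeta-q(\zeta)}\dif\zeta .
\end{equation*}
Since $q$ is even and $q(\zeta)\geq c|\zeta|^m$ with $c>0$, this is a real
Schwartz function with $\int G=1$. Hence the fields $U_r:=G_{(r)}*u$ are smooth
and $\mA$-free, obey Lemma~\ref{lem:max}, and converge to $u$ in
$\lebe^1(\Omega)$ as $r\to0$. The Fourier transform of $G_{(r)}$ is
$e^{-r^mq}$, so \eqref{eq:heat} becomes
\begin{equation*}
\partial_rU_r=mr^{m-1}LU_r=mr^{m-1}\B U_r .
\end{equation*}
With the same cut-offs $\chi_r$, the field
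\begin{equation*}
v_\eps:=U_\eps+\B\int_\eps^\infty\chi_rU_r\,mr^{m-1}\dif r
\end{equation*}
is smooth and $\mA$-free, and it satisfies \eqref{eq:point} with $mr^{m-1}$ in
place of $2r$. Lemma~\ref{lem:max} for $j\leq m$ and \eqref{eq:cut} give
$|\B(\chi_rU_r)(x)|\leq C\lambda r^{-m}$ for $r\geq s$, so \eqref{eq:bound}
holds again. Step~3, the deduction of Theorem~\ref{thm:trunc} and
Section~\ref{sec:hulls} are unchanged, since the proof of Lemma~\ref{lem:env}
below applies to $\mA$ as well.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:env}]
We use $\B$, $L$ and $m$ from Lemma~\ref{lem:pot}; for the divergence one may
take \eqref{eq:B}, $L=\Delta$ and $m=2$. Put $g:=\mQ f_p$. Then $g^{1/p}$ is the
infimum of the $1$-Lipschitz functions
$\xi\mapsto\|\dist(\xi+\psi,K)\|_{\lebe^p(\T_n)}$, $\psi\in\test$. Hence $g$ is
continuous.

Fix $\xi$, $\varphi\in\test$ and $\delta>0$. For each $x\in\T_n$ there is
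$\psi\in\test$ with
\begin{equation}\label{eq:near}
\int_{\T_n}f_p(\xi+\varphi(x)+\psi(y))\dif y<g(\xi+\varphi(x))+\delta ,
\end{equation}
and the same $\psi$ works in a neighbourhood of $x$. By compactness, we can
divide $\T_n$, up to a null set, into finitely many disjoint open cubes $Q_i$
such that \eqref{eq:near} holds on all of $Q_i$ with a single
$\psi_i\in\test$. Solving $L\Psi_i=\psi_i$ by Fourier series gives
$\Psi_i\in\test$, and so $\B\Psi_i=\psi_i$. For
$\theta_i\in\hold_c^\infty(Q_i;[0,1])$ and $N\in\N$, the map
\begin{equation*}
\varphi+N^{-m}\sum_i\B\bigl(\theta_i\Psi_i(N\,\cdot)\bigr)
=\varphi+\sum_i\theta_i\psi_i(N\,\cdot)+O(1/N)
\end{equation*}
belongs to $\test$, and the error term is uniform on $\T_n$. We use this map in
the definition of $g(\xi)$ and let $N\to\infty$. Since
$\int H(x,Nx)\dif x\to\iint H(x,y)\dif y\dif x$ for every
$H\in\hold(\T_n\times\T_n)$, we find
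\begin{equation*}
g(\xi)\leq\int_{\T_n}\int_{\T_n}
f_p\Bigl(\xi+\varphi(x)+\sum_i\theta_i(x)\psi_i(y)\Bigr)\dif y\dif x .
\end{equation*}
Now let $\theta_i\to\one_{Q_i}$ pointwise. Dominated convergence and
\eqref{eq:near} give $g(\xi)\leq\int_{\T_n}g(\xi+\varphi)\dif x+\delta$. As
$\varphi$ and $\delta$ were arbitrary, $\mQ g=g$.
\end{proof}

\end{document}
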